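# A polynomial-time polylog(OPT)-approximation for fractional hypertree width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a hypergraph of fractional hypertree width at most $\omega$, we compute a tree decomposition of fractional width $O(\omega\log^{5/2}\omega)$ in expected polynomial time. In deterministic polynomial time we obtain width $O(\omega\log^3\omega)$. The best previous polynomial-time bound was $O(\omega\log\omega\log n)$, and no bound independent of the number $n$ of vertices was known even in FPT time. This answers both open questions of Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue (FOCS 2024).

## 1. Introduction

Let $H=(V,E)$ be a hypergraph with $n$ vertices, each lying in some hyperedge, and let $\|H\|=|V|+|E|$. The *width* of a tree decomposition of $H$ is the largest fractional edge cover number of a bag. The least possible width is the *fractional hypertree width* $\mathrm{fhw}(H)$ of Grohe and Marx [8].

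Write $\alpha$ for the independence number of the primal graph and $\mu$ for the degeneracy of the incidence graph. Let $\eta\ge1$ bound the size of the intersection of any two distinct hyperedges. Logarithms are binary.

### Previous results

Suppose $\mathrm{fhw}(H)\le\omega$. Marx [14] computes a decomposition of width $O(\omega^3)$ in time $\|H\|^{O(\omega^3)}$. The best known algorithms are those of Korchemna et al. [9]:

* ratio $O(\log\omega\cdot\min\{\log 2\alpha,\ \mu,\ \omega\eta\})$ in polynomial time, which is $O(\log\omega\log n)$ in general;
* ratio $O(\log^2\omega)$ in time $n^{\lfloor\omega\rfloor}\|H\|^{O(1)}$.

Recent work [10] still cites [9] for the best approximation factor. FPT algorithms are known when $\eta$ [11], or rank and degree [12], are additional parameters.

Korchemna et al. ask whether ratio $\log^{O(1)}\omega$ is achievable in polynomial time. Less ambitiously, they ask whether any ratio $f(\omega)$ is achievable in time $g(\omega)\|H\|^{O(1)}$. The obstacle is that their separator LP has integrality gap $\Omega(\log n)$.

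### New results

**Theorem 1.** Let $s\in\{\frac12,1\}$. There is an algorithm that, given $H$ and integers $2\le q\le\omega$, either correctly reports that $\mathrm{fhw}(H)>\omega$ or outputs a tree decomposition of width
$$O\Big(\omega\,\log^s\omega\cdot\min\Big\{\frac{\log^2\omega}{\log q},\ \log 2\alpha,\ \mu\Big\}\Big).$$
For $s=1$ it is deterministic and runs in time $\|H\|^{O(q)}$. For $s=\frac12$ it is Las Vegas (it never errs) and runs in expected time $\|H\|^{O(q)}$.

Taking $q=2$, or $q=\lceil\omega^\beta\rceil$ for a fixed $\beta\in(0,1)$, gives these ratios.

| Time | Previous [9], deterministic | New, deterministic | New, Las Vegas |
|---|---|---|---|
| polynomial | $O(\log\omega\log n)$ | $O(\log\omega\cdot\min\{\log^2\omega,\log n\})$ | $O(\sqrt{\log\omega}\cdot\min\{\log^2\omega,\log n\})$ |
| $\lVert H\rVert^{O(\omega^\beta)}$ | $O(\log^2\omega)$, but in time $n^{\omega}\lVert H\rVert^{O(1)}$ | $O(\log^2\omega)$ | $O(\log^{3/2}\omega)$ |

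The first row answers both questions of [9]. Since $\mu\le2\eta\,\mathrm{fhw}(H)$ [9, Lemma 6.3], the Las Vegas algorithm also improves each of the three polynomial-time bounds of [9] by a factor $\sqrt{\log\omega}$.

On graphs, fhw is within a constant factor of treewidth. For treewidth the best known polynomial-time ratio is $O(\sqrt{\log\omega})$ [5], and every constant ratio is NP-hard according to a recent preprint [2].

**Corollary 2.** If $H$ has generalized hypertree width at most $\omega$, where $\omega\ge2$, then a tree decomposition of generalized hypertree width $O(\omega\log^3\omega\,\log(\omega\eta))$ can be computed in deterministic polynomial time.

The previous bounds in terms of $\omega$ and $\eta$ were $O(\omega^2(\omega+\eta))$ in FPT time [11] and $O(\eta\omega^2\log\omega\log(\omega\eta))$ in polynomial time [9].

### Method and credit

We strengthen the separator LP. The new LP fractionally chooses a recursive splitting of the hypergraph by bags of a known, suboptimal decomposition. For $q=2$, each step either halves the cost of the unknown separator or shrinks the region by a factor of about $n^{1/\log\omega}$. The depth is therefore $O(\log\omega)$, and the LP has polynomial size.

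We round this LP by sparsifying it one level at a time. The number of distances that must be preserved is bounded in terms of the LP value and not of $n$. Each level then costs only an additive $O(\log\omega)$ in the ratio.

The final threshold rounding and the iterative improvement of a decomposition come from [9]. An existing decomposition also guides the separator search in [4]. LPs over shallow trees of choices are familiar from directed Steiner tree [6] and from sparsest cut in bounded treewidth [3]. We also use pessimistic estimators [15], region growing [13], the Arora–Rao–Vazirani theorem [1] applied to few terminals as in [5], and the Robertson–Seymour recursion [16].

## 2. Preliminaries

Let $G$ be the primal graph of $H$: two vertices are adjacent if they share a hyperedge. Paths, components and neighbourhoods refer to $G$. Two vertex sets *touch* if they intersect or are joined by an edge. An *$A$–$B$ separator* is a vertex set meeting every $A$–$B$ path.

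For $x:V\to\mathbb R_{\ge0}$ write $x(S)=\sum_{v\in S}x(v)$, and define
$$\rho(x)=\min\Big\{\sum_e y_e: y\ge0,\ \sum_{e\ni v}y_e\ge x(v)\ \forall v\Big\}=\max\Big\{\sum_v\nu_vx(v):\nu\ge0,\ \nu(e)\le1\ \forall e\Big\}.$$
The equality is LP duality. Put $\rho(S)=\rho(\mathbf 1_S)$. Functions on subsets of $V$ are extended by zero.

The function $\rho$ is monotone, homogeneous and subadditive, and $1\le\rho(S)\le|S|$ for $S\neq\emptyset$. We use two further facts.

* **(P1)** If $V_1,V_2,\dots$ are pairwise non-touching, then $\sum_j\rho(x\mathbf 1_{V_j})\le\rho(x)$, since no hyperedge meets two of them.
* **(P2)** Consequently $x(I)\le\rho(x)$ for every independent set $I$, and $x(Q)\le2\rho(x\mathbf 1_Q)$ for every induced path $Q$.

A *$G$-distance* on $D\subseteq V$ is a symmetric function $d:D^2\to\mathbb R_{\ge0}$ such that
$$d(u,w)\le d(u,v)+d(v',w)\qquad\text{whenever $v,v'$ are equal or adjacent.}\tag{1}$$
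Its *diagonal* $x(v)=d(v,v)$ need not vanish. Nonnegative combinations of $G$-distances are $G$-distances.

For a path $P$ in $G[D]$, let $d(P)$ be the value of $d$ at its two ends. If $P$ is partitioned into consecutive subpaths $P_j$, then (1) gives $d(P)\le\sum_j d(P_j)$. In particular $d(P)\le x(P)$.

The basic example is $d_S$ for $S\subseteq V$. It equals $0$ on pairs lying in the same component of $G-S$, and $1$ on all other pairs. Its diagonal is $\mathbf 1_S$.

All numerical inputs below are rational, and $K_0$ is a sufficiently large absolute constant.

## 3. The rounding theorem

A *region tree* is a rooted tree whose nodes $t$ carry sets $X_t\subseteq D_t\subseteq V$. The root $o$ has $D_o=V$. For each child $c$ of $t$, the region $D_c$ is a component of $G[D_t\setminus X_t]$. Several children may have the same region, and a component need not have a child.

A *solution* assigns to each node $t$ a weight $p_t>0$ and a $G$-distance $d_t\le1$ on $D_t$, with diagonal $x_t$. We require $p_o=1$ and, for every component $C$ of $G[D_t\setminus X_t]$ and all $u,v\in C$,
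$$p_t\,d_t(u,v)\le\sum_{c\text{ child of }t,\ D_c=C}p_c\,d_c(u,v).\tag{2}$$
The *cost* of the solution is $\sum_tp_t(1+\rho(x_t))$.

**Theorem 3.** Let $K\ge K_0$ be an integer. Suppose we are given a solution of cost $k\le K$ on a region tree of depth $h\le2\log K$, with $\rho(X_t)\le K^2$ for all $t$. Suppose that $d_o\ge\tau\ge1/K$ on $A\times B$. Then we can compute, in deterministic polynomial time, an $A$–$B$ separator $S$ with $\rho(S)=O(k\log K/\tau)$.

### 3.1 Sparsifying one level

The first lemma is a derandomized Chernoff bound.

**Lemma 4.** Let $\lambda,\phi\in\mathbb R_{\ge0}^T$, $a^1,\dots,a^m\in[0,1]^T$, $w>0$ and $0<\delta\le\frac12$. Suppose $4m/\delta\le\exp(\delta K/4)$. In polynomial time we can compute $\bar\lambda\ge0$, with support contained in that of $\lambda$ and all nonzero entries at least $w$, such that
$$\langle\bar\lambda,\phi\rangle\le(1+\delta)\langle\lambda,\phi\rangle,\qquad|\langle\bar\lambda-\lambda,a^j\rangle|\le\delta\langle\lambda,a^j\rangle+Kw\quad\text{for all }j.$$

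*Proof.* Entries of $\lambda$ that are zero or at least $w$ are left unchanged, so assume $0<\lambda_t<w$ for all $t$. Let $\xi_t\in\{0,1\}$ be independent with mean $\pi_t=\lambda_t/w$. Put $\theta=\delta/2$ and
$$R_j^\pm=\prod_t\frac{1\pm\theta a^j_t\xi_t}{1\pm\theta a^j_t\pi_t},\qquad\Psi=\frac{\langle\xi,\phi\rangle}{\langle\pi,\phi\rangle}+\frac{\delta}{2m}\sum_j(R_j^++R_j^-),$$
omitting any term of $\Psi$ whose denominator is zero.

The function $\Psi$ is multilinear and has mean at most $1+\delta$. By the method of conditional expectations, find $\xi$ with $\Psi\le1+\delta$, and set $\bar\lambda=w\xi$. This gives the first inequality. It also gives $R_j^\pm\le4m/\delta\le\exp(\theta K/2)$.

Let $Y=\langle\xi,a^j\rangle$ and $Y_0=\langle\pi,a^j\rangle$. Since $z-z^2\le\ln(1+z)\le z$ for $|z|\le\frac12$, we have $\ln R^\pm_j\ge\pm\theta(Y-Y_0)-\theta^2Y$. Hence
$$|Y-Y_0|\le\theta Y+K/2\le\theta Y_0+\theta|Y-Y_0|+K/2.$$
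So $|Y-Y_0|\le\delta Y_0+K$. Multiplying by $w$ finishes the proof. ∎

Preserving all $n^2$ distances with Lemma 4 would bring back a dependence on $n$. The next lemma needs far fewer test vectors.

**Lemma 5.** Let $U\subseteq V$. For $t\in T$ let $d_t:U^2\to[0,1]$ be a $G$-distance on each component of $G[U]$. Let $\lambda,\phi\in\mathbb R^T_{\ge0}$, and suppose that the diagonal $x$ of $d=\sum_t\lambda_td_t$ is at most $\varepsilon$. Let $0<\delta\le\frac12$ and assume
$$32\rho(x)^2/(\varepsilon^2\delta)\le\exp(\delta K/4).\tag{3}$$
In polynomial time we can compute $\bar\lambda\ge0$, with support contained in that of $\lambda$, such that:

* (a) every nonzero entry of $\bar\lambda$ is at least $\varepsilon/K$;
* (b) $\langle\bar\lambda,\phi\rangle\le(1+\delta)\langle\lambda,\phi\rangle$;
* (c) every path $P$ in $G[U]$ has a subpath $P'$ with $(1-\delta)d(P)\le\bar d(P')+17\varepsilon$, where $\bar d=\sum_t\bar\lambda_td_t$.

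*Proof.* Start with $R=U$. While some component of $G[R]$ contains vertices $u,v$ with $d(u,v)>\varepsilon$, take an induced $u$–$v$ path in $G[R]$. Its $x$-weight exceeds $\varepsilon$. Let $Q$ be its shortest initial segment with $x(Q)\ge\varepsilon$, so that $x(Q)\le2\varepsilon$. Call $Q$ a *probe*, and delete $N[Q]$ from $R$.

The probes are pairwise non-touching induced paths. By (P1) and (P2) there are at most $2\rho(x)/\varepsilon$ of them. A path $P$ in $G[U]$ that touches no probe lies in the final set $R$, so it has $d(P)\le\varepsilon$.

Choose a vertex $z_Q$ in each probe. Apply Lemma 4 with $w=\varepsilon/K$ and the test vectors
$$a^Q_t=\max_{y\in Q}d_t(z_Q,y),\qquad a_t^{Q,Q'}=d_t(z_Q,z_{Q'})$$
for all probes $Q,Q'$, possibly equal. There are at most $8\rho(x)^2/\varepsilon^2$ test vectors, so (3) gives the hypothesis of Lemma 4. We obtain (a) and (b).

Each $a_t^Q$ is at most $\sum_{v\in Q}d_t(v,v)$. Hence $\langle\lambda,a^Q\rangle\le2\varepsilon$, and therefore
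$$d(z_Q,y)\le2\varepsilon,\qquad\bar d(z_Q,y)\le4\varepsilon\qquad(y\in Q).\tag{4}$$

For (c), let $P$ run from $u$ to $u'$. We may assume that it touches a probe. Let $v$ and $v'$ be its first and last vertices that do so. Say $v$ is equal or adjacent to $y\in Q$, and $v'$ is equal or adjacent to $y'\in Q'$. Then $P$, $Q$ and $Q'$ lie in one component of $G[U]$.

The part of $P$ before $v$ touches no probe, so $d(u,v)\le2\varepsilon$. By (1) and (4), $d(u,z_Q)\le4\varepsilon$. Likewise $d(u',z_{Q'})\le4\varepsilon$. Using the test vector $a^{Q,Q'}$, and then (1) and (4) again,
$$\begin{aligned}(1-\delta)d(P)&\le(1-\delta)d(z_Q,z_{Q'})+8\varepsilon\\&\le\bar d(z_Q,z_{Q'})+9\varepsilon\\&\le\bar d(z_Q,y)+\bar d(v,v')+\bar d(y',z_{Q'})+9\varepsilon\\&\le\bar d(v,v')+17\varepsilon.\end{aligned}$$
Take $P'$ to be the subpath from $v$ to $v'$. ∎

### 3.2 Proof of Theorem 3

Let $T_i$ be the set of nodes at depth $i$, so $T_{h+1}=\emptyset$. Extend each $d_t$ by zero to $V^2$. Put
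$$\delta=\frac1{2h+2},\qquad\varepsilon_i=K^{-3i},\qquad\kappa_t=1+\rho(x_t),\qquad\phi_t=\kappa_t+\sum_{c\text{ child of }t}\frac{p_c}{p_t}(\kappa_c+\phi_c).$$
Unfolding the recursion gives $\phi_o\le2k$.

**Step 1: sparsify each level.** We construct node weights $\lambda_t,\bar\lambda_t$ and sets $V=V_0\supseteq\dots\supseteq V_{h+1}$. Write
$$d^i=\sum_{t\in T_i}\lambda_td_t,\qquad\bar d^i=\sum_{t\in T_i}\bar\lambda_td_t,$$
with diagonals $x^i$ and $\bar x^i$. We maintain the following invariant.

> On $V_i$ we have $\bar x^i\le\varepsilon_i$. If $t\in T_i$ and $\bar\lambda_t>0$, then each component of $G[V_i]$ is contained in $D_t$ or disjoint from it.

It holds for $i=0$ with $\bar\lambda_o=1$. It implies that $\bar d^i$ is a $G$-distance on each component of $G[V_i]$.

For $i=0,\dots,h$, do the following.

1. For $c\in T_{i+1}$ with parent $t$, set $\lambda_c=\bar\lambda_tp_c/p_t$.
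2. Obtain $U_{i+1}$ from $V_i$ by deleting all sets $X_t$ with $t\in T_i$ and $\bar\lambda_t>0$, and all vertices $v$ with $x^{i+1}(v)>\varepsilon_{i+1}$.
3. Apply Lemma 5 to $U_{i+1}$, $\varepsilon_{i+1}$, the vector $\phi$, and the nodes $c\in T_{i+1}$ with $\lambda_c>0$. This defines $\bar\lambda_c$. Set $\bar\lambda_c=0$ for the other nodes of $T_{i+1}$.
4. Set $V_{i+1}=\{v\in U_{i+1}:\bar x^{i+1}(v)\le\varepsilon_{i+1}\}$ and $F_i=V_i\setminus V_{i+1}$.

Suppose that $\lambda_c>0$ and that a connected subset of $U_{i+1}$ meets $D_c$. That subset lies in $D_t\setminus X_t$, where $t$ is the parent of $c$, and hence it lies in $D_c$. So $d_c$ is a $G$-distance on each component of $G[U_{i+1}]$, as Lemma 5 requires, and the invariant is preserved.

Similarly, let $Q$ be a path in $G[U_{i+1}]$, and let $t\in T_i$ have $\bar\lambda_t>0$. Then $Q$ either avoids $D_t$ or lies in one component of $G[D_t\setminus X_t]$. Summing (2) over such $t$ with multipliers $\bar\lambda_t/p_t$ gives
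$$\bar d^i(Q)\le d^{i+1}(Q).\tag{5}$$

It remains to track the cost and verify (3). With sums over $t\in T_i$, let
$$k_i=\sum\lambda_t\kappa_t,\qquad\bar k_i=\sum\bar\lambda_t\kappa_t,\qquad\Phi_i=\sum\bar\lambda_t\phi_t.$$
Then $\rho(x^i)\le k_i$ and $\rho(\bar x^i)\le\bar k_i$. By the definition of $\phi$,
$$\Phi_i=\bar k_i+k_{i+1}+\sum_{c\in T_{i+1}}\lambda_c\phi_c.$$
At the start of round $i$, Lemma 5(b) for the earlier rounds gives $k_{i+1}\le\Phi_i\le(1+\delta)^i\,2k\le4K$. So the left side of (3) is at most $\exp(O(\log^2K))$, while its right side is $\exp(\Omega(K/\log K))$. Thus (3) holds for $K\ge K_0$.

Lemma 5(b) now gives $\Phi_i\ge\bar k_i+k_{i+1}+\Phi_{i+1}/(1+\delta)$. Since $(1+\delta)^h\le2$, telescoping yields
$$\sum_{i=0}^h(\bar k_i+k_{i+1})\le4k.\tag{6}$$

**Step 2: define vertex lengths.** Put
$$\ell(v)=\bar x^i(v)+18\varepsilon_{i+1}\quad(v\in F_i),\qquad\ell(v)=0\quad(v\in V_{h+1}).$$
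On $F_i$ we have $\varepsilon_{i+1}\le\ell\le2\varepsilon_i$. By construction,
$$\varepsilon_{i+1}\mathbf 1_{F_i}\le x^{i+1}+\bar x^{i+1}+\varepsilon_{i+1}\sum_{t\in T_i,\ \bar\lambda_t>0}\mathbf 1_{X_t}.$$
Every nonzero $\bar\lambda_t$ with $t\in T_i$ is at least $\varepsilon_i/K$, and $\kappa_t\ge1$. So the last sum has at most $K\bar k_i/\varepsilon_i$ terms, each with $\rho(X_t)\le K^2$. It follows that $\varepsilon_{i+1}\rho(F_i)\le k_{i+1}+\bar k_{i+1}+\bar k_i$. By (6),
$$\sum_{i=0}^h\rho(\ell\mathbf 1_{F_i})\le\sum_{i=0}^h\big(\bar k_i+18\varepsilon_{i+1}\rho(F_i)\big)=O(k).\tag{7}$$

**Step 3: all $A$–$B$ paths are long.** Let $\theta_i=(1-\delta)^{h+1-i}$. We claim that every path $P$ in $G[V_i]$ satisfies
$$\theta_i\,\bar d^i(P)\le\ell(P)+18\varepsilon_{i+1}.\tag{8}$$
We use downward induction on $i$. The case $i=h+1$ is trivial.

Suppose that $P$ has $j$ vertices in $F_i$. Deleting them leaves at most $j+1$ subpaths $Q$, each in $G[V_{i+1}]$. By (5), Lemma 5(c) and induction, each $Q$ has a subpath $Q'$ with
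$$\theta_i\bar d^i(Q)\le\theta_{i+1}\bar d^{i+1}(Q')+17\varepsilon_{i+1}\le\ell(Q')+18\varepsilon_{i+2}+17\varepsilon_{i+1}\le\ell(Q)+18\varepsilon_{i+1}.$$
Consequently
$$\theta_i\bar d^i(P)\le\bar x^i(P\cap F_i)+\sum_Q\ell(Q)+18(j+1)\varepsilon_{i+1}=\ell(P)+18\varepsilon_{i+1},$$
which proves (8). Since $\theta_0\ge\frac12$, every $A$–$B$ path $P$ has $\ell(P)\ge\tau/2-18K^{-3}\ge\tau/4$.

**Step 4: cut at a threshold.** This is the rounding of [9], analysed separately on each $F_i$. Discard the components of $G$ that miss $A$. Let $\sigma(v)$ be the least $\ell$-weight of a path from $A$ to $v$, counting both ends. For $0<r\le\tau/4$ put
$$S_r=\{v:\sigma(v)-\ell(v)<r\le\sigma(v)\}.$$
On any $A$–$B$ path, the first vertex with $\sigma\ge r$ exists and belongs to $S_r$. So $S_r$ is an $A$–$B$ separator. It avoids $V_{h+1}$, where $\ell=0$.

For a hyperedge $e$ let $r_e=\min_{v\in e}\sigma(v)$. Then $\sigma(v)-\ell(v)\le r_e\le\sigma(v)$ for all $v\in e$. Thus each $v\in e\cap S_r\cap F_i$ satisfies
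$$\max\{\varepsilon_{i+1},|r-r_e|\}\le\ell(v)\le2\varepsilon_i.$$
Let $y$ be an optimal fractional cover of $\ell\mathbf 1_{F_i}$. Give $e$ the weight $y_e/\max\{\varepsilon_{i+1},|r-r_e|\}$ if $|r-r_e|\le2\varepsilon_i$, and weight zero otherwise. These weights fractionally cover $S_r\cap F_i$. Integrating,
$$\int_0^{\tau/4}\rho(S_r\cap F_i)\,dr\le2\big(1+\ln(2K^3)\big)\,\rho(\ell\mathbf 1_{F_i}).$$
Sum over $i$ and use (7). Some $r$ then has $\rho(S_r)=O(k\log K/\tau)$. There are $O(n)$ distinct sets $S_r$, and we return the cheapest. ∎

## 4. A small relaxation

If $\omega\ge n$, a single bag proves Theorem 1, so assume $\omega<n$. In Sections 4 and 5 we are given an integer $K\ge\max\{K_0,\omega^2\}$ and a tree decomposition of width at most $K$ on a tree $\mathcal T$ with $O(n)$ nodes.

We use two standard facts about trees.

* **(T1)** A tree with nonnegative node weights has a set of fewer than $b$ nodes whose removal leaves components of at most a $1/b$ fraction of the total weight. To find it, repeatedly select a lowest node whose remaining subtree exceeds that fraction, and delete that subtree.
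* **(T2)** Closing a set of nodes under least common ancestors at most doubles its size. Each component left by removing the closed set has at most two neighbours in that set.

**Lemma 6.** Given $D\subseteq V$ and an integer $b\ge2$, we can list a family $\mathcal X(D)$ of at most $(2b+1)^{2q}$ sets $X\subseteq D$, each with $\rho(X)\le2qK$, with the following property. For every $S\subseteq D$ there is $X\in\mathcal X(D)$ such that each component $C$ of $G[D\setminus X]$ satisfies
$$|C|\le|D|/b\qquad\text{or}\qquad\rho(S\cap C)\le\rho(S)/q.$$

*Proof.* Assign each vertex of $D$ to one node of $\mathcal T$ whose bag contains it. By (T1) and (T2), we can find a set $M$ of at most $2b$ nodes such that each component of $\mathcal T-M$ receives at most $|D|/b$ vertices and has at most two neighbours. Let $\mathcal X(D)$ consist of the intersections of $D$ with unions of at most $2q$ bags of nodes in $M$.

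Given $S$, take an optimal fractional cover $y$ of $S$. Place each weight $y_e$ on one node whose bag contains $e$. By (T1), there is a set $M'$ of fewer than $q$ nodes such that each component of $\mathcal T-M'$ has weight at most $\rho(S)/q$.

In $M'$, replace each node outside $M$ by the neighbours of its component in $\mathcal T-M$. This gives a set $M''\subseteq M$ of at most $2q$ nodes. Let $X$ be the corresponding member of $\mathcal X(D)$.

Let $C$ be a component of $G[D\setminus X]$. The nodes whose bags meet $C$ lie in a single component $\mathcal T'$ of $\mathcal T-M''$. There are two cases.

* If $\mathcal T'$ contains a node of $M'$, then it is a component of $\mathcal T-M$. Hence $|C|\le|D|/b$.
* Otherwise $\mathcal T'$ has weight at most $\rho(S)/q$. It carries the weight of every hyperedge meeting $C$, so $\rho(S\cap C)\le\rho(S)/q$. ∎

Set
$$g=\lceil\log_q\omega\rceil,\qquad b=\lceil n^{1/g}\rceil,\qquad h=2g+1.$$
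Build a region tree with $X_o=\emptyset$ as follows. A node $t$ of depth less than $h$ has one child $c$ with $(D_c,X_c)=(C,X)$ for each component $C$ of $G[D_t\setminus X_t]$ and each $X\in\mathcal X(C)$.

We have $h=O(\log\omega/\log q)$, $h\le2\log K$ and $\rho(X_t)\le2qK\le K^2$. Each vertex lies in the regions of at most $(2b+1)^{2qi}$ nodes of depth $i$. Since $h\le3g$ and $(2b+1)^g\le5^gn\le5n^4$, the tree has $n^{O(q)}$ nodes.

Let $\mathcal L$ be the following linear system in nonnegative variables $p_t$, $y_{t,e}$ and $\hat d_t(u,v)$, where $u,v\in D_t$.

* $p_o=1$, and each $\hat d_t$ is a $G$-distance on $D_t$ with $\hat d_t\le p_t$.
* Inequality (2) holds with $\hat d_t$ and $\hat d_c$ in place of $p_td_t$ and $p_cd_c$.
* $\sum_{e\ni v}y_{t,e}\ge\hat d_t(v,v)$ for all $t$ and all $v\in D_t$.
* $\sum_ey_{o,e}\le\omega$ and $\sum_t\big(p_t+\sum_ey_{t,e}\big)\le2(h+1)\omega$.

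Given a feasible point, delete the nodes with $p_t=0$ together with their descendants, and put $d_t=\hat d_t/p_t$. This gives a solution in the sense of Section 3. It has $\rho(x_o)\le\omega$ and cost at most $2(h+1)\omega\le K$, so Theorem 3 applies to it.

**Lemma 7.** If $\rho(S)\le\omega$, then $\mathcal L$ has a feasible point with $\hat d_o=d_S$.

*Proof.* Call the root *active*. For each active node $t$ of depth less than $h$, and each component $C$ of $G[D_t\setminus X_t]$ that meets $S$, activate one child with region $C$. Choose this child by applying Lemma 6 to $S\cap C$.

Along an active branch starting at depth 1, each step divides the size of the region by at least $b$, or divides $\rho(S\cap\text{region})$ by at least $q$. Both quantities are at least 1 while the region meets $S$. So each kind of step occurs at most $g$ times. It follows that, for an active node $t$ of depth $h=2g+1$, no component of $G[D_t\setminus X_t]$ meets $S$: such a component would give a $(2g+1)$-st step.

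For active $t$, set $p_t=1$, let $\hat d_t$ be the restriction of $d_S$ to $D_t$, and let $y_t$ be an optimal fractional cover of $S\cap D_t$. Set all other variables to zero.

Consider (2) at an active node. If $C$ meets $S$, it holds with equality. If $C$ misses $S$, then $d_S$ vanishes on $C^2$.

Finally, the active regions at any fixed depth $i\ge1$ are pairwise non-touching, and each meets $S$. By (P1), their values $\rho(S\cap D_t)\ge1$ sum to at most $\omega$. So each depth, including depth 0, contributes at most $2\omega$ to the last constraint. ∎

## 5. Balanced separators

**Lemma 8.** There is a constant $\gamma\in(0,1]$ with the following property. Let $f\le1$ be a pseudometric on $M$ points whose average over all $M^2$ ordered pairs is at least $\frac18$.

* (a) In polynomial time we can find two sets of at least $\gamma M$ points each, at distance at least $\gamma/\log M$.
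* (b) If the matrix $(1-2f(u,v))_{u,v}$ is positive semidefinite, then in expected polynomial time we can find such sets at distance at least $\gamma/\sqrt{\log M}$.

*Proof.* (a) A ball of radius $\frac1{32}$ contains at most $\frac{31}{32}M$ points, since otherwise the average distance is below $\frac1{16}+\frac2{32}$. Put $\Delta=\gamma/\log M$.

Repeatedly choose a remaining point, and let $B_j$ be the set of remaining points within distance $j\Delta$ of it. Take the least $j\ge0$ with $|B_{j+1}|\le\frac{65}{64}|B_j|$. Make $B_j$ a cluster and remove $B_{j+1}$. Here $j=O(\log M)$, so $j\Delta\le\frac1{32}$ if $\gamma$ is small.

The clusters are at pairwise distance more than $\Delta$. Together they contain at least $\frac{63}{64}M$ points, and each contains at most $\frac{62}{64}M$. So they can be split into two groups of at least $M/64$ points each.

(b) This is the structure theorem of Arora, Rao and Vazirani [1, Theorem 1]. That theorem concerns $M$ unit vectors whose squared distances satisfy the triangle inequality and have average $\Omega(1)$. It finds, in randomized polynomial time, two sets of $\Omega(M)$ vectors at squared distance $\Omega(1/\sqrt{\log M})$. Our matrix is the Gram matrix of unit vectors with squared distances $4f$. The output can be checked, so we repeat until success. ∎

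The next result is used only for the terms $\log2\alpha$ and $\mu$ in Theorem 1.

**Fact 9** ([9, Theorem 4.1]). If $x:V\to[0,1]$ has $x(P)\ge1$ for every $A$–$B$ path $P$, then one can compute in polynomial time an $A$–$B$ separator $S$ with $\rho(S)\le\min\{8+4\ln\alpha,\ 6\mu\}\,\rho(x)$.

Put
$$\tau=1/\lceil72\gamma^{-1}\log^sK\rceil,\qquad\Gamma=\min\{h\log K,\ \log2\alpha,\ \mu\}.$$
Note that $1/K\le\tau\le1/72$ and $\Gamma\ge1$.

**Lemma 10.** Let $Z\subseteq V$ and $W=\rho(Z)$, with $32\omega/\tau\le W\le K$. In time $\|H\|^{O(q)}$ (expected, if $s=\frac12$) we can either correctly report that $\mathrm{fhw}(H)>\omega$, or find $A,B\subseteq Z$ and an $A$–$B$ separator $S$ with
$$\rho(A),\rho(B)\ge\gamma W/2,\qquad\rho(S)=O(\omega\Gamma/\tau).$$

*Proof.* Compute $\nu\ge0$ supported on $Z$ with $\nu(Z)=W$ and $\nu(e)\le1$ for all $e$. By duality, $\sum_v\nu_vx(v)\le\rho(x)$ for every $x\ge0$.

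*The program.* Add to $\mathcal L$ variables for a pseudometric $f\le1$ on $Z$, subject to
$$f(u,v)\le\hat d_o(u,v)+1/K,\qquad\sum_{u,v}\nu_u\nu_vf(u,v)\ge W^2/3.$$
If $s=\frac12$, also require that $(1-2f(u,v))_{u,v}$ be positive semidefinite.

Suppose $\mathrm{fhw}(H)\le\omega$. Apply (T1) with $b=2$ to an optimal decomposition. This gives a set $S^*$ with $\rho(S^*)\le\omega$ such that every component of $G-S^*$ has $\nu$-weight at most $W/2$. As $\nu(S^*)\le\omega\le W/2$, some union $L$ of these components has $W/4\le\nu(L)\le W/2$.

Let $f_L(u,v)=|\mathbf 1_L(u)-\mathbf 1_L(v)|$. Then $f_L\le d_{S^*}$ and $\sum\nu_u\nu_vf_L(u,v)\ge3W^2/8$. The matrix $(1-2f_L(u,v))$ is positive semidefinite of rank one. So the program is feasible by Lemma 7.

Moreover, a whole box of choices of $f$ is feasible. Consider any symmetric $f$ with zero diagonal whose off-diagonal entries are within $1/(10nK)$ of $(1-\frac1K)f_L+\frac1{2K}$. At the centre of this box, the triangle inequalities on distinct points have slack at least $1/(2K)$, and the least eigenvalue is at least $1/K$. Throughout the box, $(1-\frac1K)f_L\le f\le\min\{1,f_L+\frac1K\}$. So all constraints hold.

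The convex set of feasible $f$ has a polynomial-time separation oracle, by linear programming and Gaussian elimination. The ellipsoid method [7] therefore finds an exactly feasible rational point, or certifies that no such box exists. In the latter case we report $\mathrm{fhw}(H)>\omega$.

*Reducing to $O(W)$ points.* Let $Z'=\{v\in Z:x_o(v)\le\tau\}$. Then $\nu(Z\setminus Z')\le\omega/\tau\le W/32$. Let $I$ be a maximal independent subset of $Z'$. By (P2), $|I|\le W$. Map each $v\in Z'$ to an equal or adjacent vertex $\pi(v)\in I$. Then
$$f(v,\pi(v))\le2\tau+1/K\le3\tau.$$

Form a multiset with $\lfloor32\,\nu(\pi^{-1}(z))\rfloor$ copies of each $z\in I$. Its size $M$ satisfies $30W\le M\le32W\le K^2$. Choose $0\le\nu'\le\nu$, supported on $Z'$, such that $32\nu'(\pi^{-1}(z))$ is the number of copies of $z$. Then $\nu'(Z)\ge\frac{15}{16}W$, and so
$$\sum_{u,v\in Z'}\nu'_u\nu'_v\,f(\pi(u),\pi(v))\ge\Big(\frac13-\frac18-6\tau\Big)W^2\ge\frac{W^2}8.$$
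Hence the average of $f$ on the multiset is at least $\frac18$.

Lemma 8 gives two sets of at least $\gamma M$ copies each, at distance at least $\gamma/(2\log^sK)\ge36\tau$. Let $A$ and $B$ be the preimages under $\pi$ of their underlying vertex sets. Then $\rho(A)\ge\nu(A)\ge\gamma M/32\ge\gamma W/2$, and likewise for $B$. On $A\times B$ we have $d_o\ge36\tau-6\tau-1/K\ge\tau$.

*Rounding.* Theorem 3 gives an $A$–$B$ separator of cover number $O(\omega h\log K/\tau)$. Every $A$–$B$ path $P$ has $x_o(P)\ge d_o(P)\ge\tau$, so Fact 9 applies to $\min\{1,x_o/\tau\}$. It gives a separator of cover number $O(\omega\min\{\log2\alpha,\mu\}/\tau)$. Return the cheaper of the two. ∎

## 6. Building the decomposition

**Lemma 11.** Suppose we are given a tree decomposition with $O(n)$ nodes and width at most $K$, where $K\ge\max\{K_0,\omega^2\}$. Within the time bound of Lemma 10, we can either correctly report that $\mathrm{fhw}(H)>\omega$, or compute a tree decomposition with at most $n+1$ nodes whose width is $O(\omega\Gamma\log^sK)$ and at most $K/2$.

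*Proof.* Call an output of Lemma 10 *acceptable* if $2\rho(S)+1\le\gamma W/2$. Let $W_0=C_0\omega\Gamma/\tau$, where $C_0\ge32$ is an absolute constant large enough that the output is always acceptable when $W\ge W_0$. The algorithm does not need to know $W_0$. Since $W_0=O(\sqrt K\log^3K)$, we have $2W_0+2\le K/2$ once $K_0$ is large.

We describe a recursive procedure. Its input is a connected set $C$ with $\rho(N(C))\le W_0$. Its output is a tree decomposition of $G[N[C]]$ whose root bag contains $N(C)$.

Start with $Z=N(C)$ and repeat the following steps.

1. Add a vertex of $C\setminus Z$ to $Z$. If now $C\subseteq Z$, return the single bag $Z$.
2. If $W=\rho(Z)\ge32\omega/\tau$, run Lemma 10. If it reports $\mathrm{fhw}(H)>\omega$, stop with that report. If its output is acceptable, leave the loop.

Before each addition we have $\rho(Z)\le W_0$. So $W\le W_0+1\le K$ throughout.

After the loop, create the root bag $Z\cup(S\cap C)$. Its cover number is at most $2W_0+2$. Recurse on each component $C'$ of $G[C\setminus(Z\cup S)]$, and attach the results below the root bag. This is a valid tree decomposition, because the root bag contains every $N(C')$.

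We check that $\rho(N(C'))\le W_0$. Let $R$ be the component of $G-S$ containing $C'$. Then $N(C')\subseteq(Z\cap R)\cup S$. The set $R$ misses one of $A$ and $B$, say $B$. So $R$ does not touch $B\setminus S$, and (P1) gives
$$\rho(Z\cap R)\le W-\rho(B\setminus S)\le W-\gamma W/2+\rho(S).$$
Hence $\rho(N(C'))\le W-\gamma W/2+2\rho(S)\le W-1\le W_0$.

Run the procedure on each component of $G$, and join the results by an empty bag. Every call removes a vertex of its set $C$ from further consideration, so there are at most $n$ calls. ∎

**Proof of Theorem 1.** Let $K^*=\max\{K_0,\omega^2\}$. Start with the one-bag decomposition and $K=\max\{n,K^*\}$. Apply Lemma 11, replace $K$ by $\max\{\lceil K/2\rceil,K^*\}$, and repeat. Stop after the application with $K=K^*$.

There are $O(\log n)$ applications. In the last one, $\log K=O(\log\omega)$ and $h=O(\log\omega/\log q)$. So the width $O(\omega\Gamma\log^sK)$ is the claimed bound. Randomness is used only in Lemma 8(b). ∎

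**Proof of Corollary 2.** We have $\mathrm{fhw}(H)\le\omega$. Theorem 1 with $s=1$ and $q=2$ gives a decomposition in which each bag $Y$ has a fractional cover $y$ of weight at most $k=O(\omega\log^3\omega)$.

Select the at most $2k$ hyperedges with $y_e\ge\frac12$, and let $Y'$ be the part of $Y$ that they leave uncovered. A hyperedge $e$ meeting $Y'$ has $y_e<\frac12$, so
$$\tfrac12|e\cap Y'|\le\sum_{e'\ne e}y_{e'}\,|e\cap e'|\le k\eta.$$
Thus every hyperedge contains at most $2k\eta$ vertices of $Y'$. By the standard LP analysis of greedy set cover, the greedy algorithm covers $Y'$ with at most $k(1+\ln(2k\eta))$ hyperedges. ∎
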